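\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\bs}[1]{\boldsymbol{#1}}
\newcommand{\wh}{\widehat}
\newcommand{\size}[1]{\langle#1\rangle}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Birch's theorem in polynomially many variables]{Birch's theorem in function fields with polynomially many variables and no condition on the size of the constant field}
\author{Claude}
\date{Autonomous unpublished manuscript}

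\begin{abstract}
We prove the expected asymptotic formula for the number of zeros in $\mb{F}_q[t]$ of a system of $R$ forms of degree $d$, for every finite field $\mb{F}_q$ of characteristic greater than $d$, once the singular locus has codimension at least $CRd^5(\log d)^2$, with $C$ an absolute constant. Weak approximation follows. In this generality the bounds previously known were exponential in $d$. The main ingredient is an estimate for complete exponential sums which remains effective below the range of Deligne's theorem, and whose dependence on $d$ is close to best possible.
\end{abstract}
\maketitle

\section{Introduction}
Birch \cite{birch} showed that the integer zeros of a system of forms obey the Hardy--Littlewood formula when the number of variables is exponentially large in the degree, and Lee \cite{lee} carried this theorem over to $\mb{F}_q[t]$. Our aim is to replace the exponential in Lee's theorem by a polynomial, while keeping all of the fields and all of the systems that his theorem allows. Let $s,d,R$ be positive integers with $d\geq2$, and let $q$ be a power of a prime $p$. Put $\mb{A}=\mb{F}_q[t]$ and $\mb{K}=\mb{F}_q(t)$. We consider the affine variety $X$ given by
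\[F_1(\bs{x})=\dots=F_R(\bs{x})=0,\]
where $\bs{F}=(F_1,\dots,F_R)$ is a system of forms of degree $d$ in $\mb{A}[x_1,\dots,x_s]$.

We adopt the notation of \cite{lee}. Thus $\ord$ denotes the degree, $\size{\alpha}=q^{\ord\alpha}$, and $\wh{Y}=q^Y$. The completion of $\mb{K}$ for $\size{\cdot}$ is $\mb{K}_\infty$, and the size of a tuple is the largest size of a coordinate. Points over $\mb{K}_\infty$ are called \emph{real}, and points over the completion at a monic irreducible $\varpi$ are called \emph{$\varpi$-adic}. The singular locus $\Sing X$ is the set of points of $X$ at which the Jacobian matrix $\nabla\bs{F}$ has rank less than $R$. For a positive integer $P$, let $\rho(P)$ count the $\bs{x}\in\mb{A}^s$ on $X$ with $\size{\bs{x}}<\wh{P}$. Theorem 1.1 of \cite{lee} evaluates $\rho(P)$ asymptotically when $p>d$ and
\begin{equation}\label{eq:lee}
s-\dim\Sing X>R(R+1)(d-1)2^{d-1}.\end{equation}
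We prove the following.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ with the following property. Suppose that $p>d$ and
\begin{equation}\label{eq:hyp}
s-\dim\Sing X\geq CRd^5(\log d)^2.\end{equation}
Then, as $P\to\infty$, we have
\[\rho(P)=\wh{P}^{s-Rd}\big(\mf{S}\mc{J}+O(\wh{P}^{-1})\big).\]
The singular series $\mf{S}$ and the singular integral $\mc{J}$ converge absolutely. They are positive if $X$ has a non-singular real point and a non-singular $\varpi$-adic point for each $\varpi$.

If $p\geq2d$, the right side of \eqref{eq:hyp} may be replaced by $CRd^4\log d$. If $q\geq d^3$, it may be replaced by $24Rd^2$, and the condition $p>d$ may be relaxed to $p\nmid d$.
\end{thm}

The quantities $\mf{S}$ and $\mc{J}$ are those of \cite{lee}, and are recalled in \S7. The same argument gives weak approximation.

\begin{thm}\label{thm:wa}
Under any of the hypotheses of Theorem \ref{thm:main}, the variety $X\setminus\Sing X$ satisfies weak approximation if it has a point over each completion of $\mb{K}$.
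\end{thm}

When $X$ is non-singular away from the origin, the local conditions in both theorems hold automatically. Indeed $s>Rd^2$, so the Lang--Tsen theorem (see \cite{greenberg}) supplies a non-zero rational point.

The closest earlier result is due to Hase-Liu \cite{haseliu}, who builds on work of Pugin \cite{pugin} and Sawin \cite{sawin}. For a single non-singular form and $p>d$, he obtains the asymptotic formula when
\[s\big(\tfrac12-\log_q(d-1)\big)>d(d-1).\]
This is quadratic in $d$ for large $q$. However, it requires $q>(d-1)^2$, since the method rests on Deligne's bound $(d-1)^\nu q^{\nu/2}$ for a sum in $\nu$ variables, which is otherwise trivial. For the fields $\mb{F}_p$ with $d<p\leq(d-1)^2$, the only earlier bounds for arbitrary forms that we know of come from Weyl differencing, and are exponential in $d$. The same is true over $\mb{Z}$ (see \cite{diao} for recent work). Theorem \ref{thm:main} gives a polynomial bound for these fields as well. It also allows singular systems, and its dependence on $R$ is linear.

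The new ingredient concerns finite fields alone. For a polynomial $f$ of degree at most $d$, let $f^*$ be its homogeneous part of degree $d$, and let $r(f)$ be the codimension of the affine variety $\nabla f^*=\bs{0}$ over the algebraic closure. Write $e_q(a)=e^{2\pi i\tr(a)/p}$ for $a\in\mb{F}_q$.

\begin{thm}\label{thm:sums}
There is an absolute constant $c_0>0$ with the following property. Let $p>d\geq2$, and put
\[H=\frac{p}{p-d+1},\qquad\sigma=\frac{c_0}{H(d^2\log 2H+\log p)\log p}.\]
Then every $f\in\mb{F}_q[x_1,\dots,x_\nu]$ of degree at most $d$ satisfies
\begin{equation}\label{eq:adm}
\Big|q^{-\nu}\sum_{\bs{x}\in\mb{F}_q^\nu}e_q(f(\bs{x}))\Big|\leq q^{-\sigma r(f)}.\end{equation}
\end{thm}

For $q=p=2d+1$ the bound has the shape $\exp(-c\,r(f)/d^2)$, and for $q=p=d+1$ it has the shape $\exp(-c\,r(f)/(d^3\log d))$. The form $x_1^d+\dots+x_\nu^d$ shows that the first is best possible apart from the value of $c$, and the second apart from a factor $\log d$. In these two cases its normalised sum is the $\nu$-th power of $(1+(p-1)\cos(2\pi/p))/p$ and of $(1+(p-1)e^{2\pi i/p})/p$ respectively.

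Our results fall short of what one expects, namely that a number of variables linear in $d$ should suffice for non-singular systems over every finite field. The examples just given show that \eqref{eq:adm} cannot be sharpened enough to achieve this. Nor can small characteristics be reached in this way. Over $\mb{F}_2$, a sum of $j$ products of $d$ variables, all distinct, has $r(f)=2j$ and normalised sum $(1-2^{1-d})^j$. We have not tried to make $C$ small, so \eqref{eq:lee} remains preferable for small $d$. For one non-singular form and large $q$, the constant in \cite{haseliu} is better than ours.

We now indicate the method and its sources. The sum in \eqref{eq:adm} is first bounded in terms of the Jordan blocks of multiplication by $f^*$ modulo $(x_1^p,\dots,x_\nu^p)$. This is a dimension count in the tradition of Smolensky \cite{smolensky}. It was suggested by the work of Chattopadhyay, Hatami, Lee, Lovett, Tal and Viola \cite{chlltv}, who showed that such counts give exponentially small correlations for functions that split over disjoint blocks of variables (see also \cite{more}, where filtrations are used). For diagonal forms these Jordan blocks were studied by Han and Monsky \cite{hanmonsky}. A general form has no splitting of this kind, and our main task is to manage without one. We do so with the aid of the pure resolutions of Eisenbud and Schreyer \cite{es}. On the minor arcs we use a version of the repulsion argument of Rydin Myerson \cite{myerson}. Lemma \ref{lem:small} below is a relative of the codimension estimate of \cite{haseliu}, with a different proof.

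The paper is arranged as follows. In \S2 we set up the circle method. Theorem \ref{thm:sums} is proved in \S3, which is independent of \S2. In \S4 we define the major and minor arcs, and relate them to the singular loci of our phases. The minor arcs are estimated in \S5 and the major arcs in \S6. The singular series and singular integral are treated in \S7, and Theorems \ref{thm:main} and \ref{thm:wa} are deduced in \S8. An appendix constructs the resolutions needed in \S3.

\section{The Hardy--Littlewood method over function fields}
Let $\mb{T}=\{\alpha\in\mb{K}_\infty:\size{\alpha}<1\}$, and normalise Haar measure on $\mb{K}_\infty$ so that $\mb{T}$ has measure $1$. Write $\{\alpha\}\in\mb{T}$ for the fractional part of $\alpha$, write $\res\alpha$ for its coefficient of $t^{-1}$, and put $E(\alpha)=e_q(\res\alpha)$. We use $\size{\cdot}$, $\{\cdot\}$ and $\res$ also on $\overline{\mb{F}}_q((1/t))$.

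Fix a monic $h\in\mb{A}$, tuples $\bs{b}\in\mb{A}^s$ and $\bs{\xi}\in\mb{K}_\infty^s$, and an integer $N\geq0$. Put
\[\mc{B}=\{\bs{z}\in\mb{K}_\infty^s:\size{\bs{z}-\bs{\xi}}<\wh{N}^{-1}\}.\]
Except in \S3 and the appendix, implicit constants may depend on $q$, $\bs{F}$, $h$, $\bs{b}$, $\bs{\xi}$, $N$ and the exponent $\sigma$ introduced below. Let $m\in\mb{A}$ be monic of large degree $P$, and let $\mc{X}$ be the set of $\bs{x}\in\mb{A}^s\cap m\mc{B}$ with $\bs{x}\equiv\bs{b}\pmod h$. If $Q=P-N-\ord h$, and $\mc{V}_Q$ denotes the space of polynomials of degree less than $Q$, then $\mc{X}=\bs{x}_0+h\mc{V}_Q^s$ for some $\bs{x}_0$. Define
\[T(\bs{\alpha})=\wh{Q}^{-s}\sum_{\bs{x}\in\mc{X}}E(\bs{\alpha}\cdot\bs{F}(\bs{x})).\]
By orthogonality, the number of zeros of $\bs{F}$ in $\mc{X}$ is
\begin{equation}\label{eq:count}
\rho_{h,\bs{b}}(m)=\wh{Q}^s\int_{\mb{T}^R}T(\bs{\alpha})\dd\bs{\alpha}.\end{equation}

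The sum $T(\bs{\alpha})$ is a complete exponential sum over the $sQ$ coefficients of $\bs{y}\in\mc{V}_Q^s$. With $\bs{G}=h^d\bs{F}$, the part of degree $d$ of its phase is the form
\[f_{\bs{\alpha}}(\bs{y})=\res(\bs{\alpha}\cdot\bs{G}(\bs{y})).\]
Put $r_Q(\bs{\alpha})=r(f_{\bs{\alpha}})$. We call $\sigma>0$ \emph{admissible} for $q$ and $d$ if \eqref{eq:adm} holds for all $\nu$ and all $f$ of degree at most $d$. For such $\sigma$ we have
\begin{equation}\label{eq:Tbound}
|T(\bs{\alpha})|\leq q^{-\sigma r_Q(\bs{\alpha})}.\end{equation}

Finally, let $V^*$ be Birch's singular locus, which consists of all $\bs{x}\in\overline{\mb{K}}^s$ with $\rk\nabla\bs{F}(\bs{x})<R$, and put $B=s-\dim V^*$. As $\Sing X$ is cut out of the cone $V^*$ by $R$ forms, we have
\begin{equation}\label{eq:B}
B\geq s-\dim\Sing X-R.\end{equation}
We assume that $B\geq1$.

\section{A substitute for Weyl's inequality}
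This section contains the proof of Theorem \ref{thm:sums}. Throughout, $p>d\geq2$ until Lemma \ref{lem:large}, and $\mb{L}$ is a field of characteristic $p$. Write
\[\Lambda_\nu=\mb{L}[x_1,\dots,x_\nu]/(x_1^p,\dots,x_\nu^p).\]
If $f$ is a form of positive degree, then $f^p=0$ in $\Lambda_\nu$. The Jordan blocks of multiplication by $f$ therefore have size at most $p$. We call a block \emph{short} if its size is less than $p$, and we let
\[\Delta(f)=1-p^{1-\nu}\rk(f^{p-1}:\Lambda_\nu\to\Lambda_\nu)\]
be the proportion of $\Lambda_\nu$ occupied by short blocks. This does not change when $\mb{L}$ is extended. Our first lemma explains its relevance.

\begin{lem}\label{lem:filtration}
If $f\in\mb{F}_p[x_1,\dots,x_\nu]$ has degree at most $d$, then
\[\Big|p^{-\nu}\sum_{\bs{x}\in\mb{F}_p^\nu}e_p(f(\bs{x}))\Big|\leq\Delta(f^*).\]
\end{lem}
\begin{proof}
Filter the algebra of functions $\mb{F}_p^\nu\to\mb{F}_p$ by degree. The associated graded algebra is $\Lambda_\nu$. The number $N_a$ of solutions of $f(\bs{x})=a$ is the rank of multiplication by $1-(f-a)^{p-1}$. This operator raises the filtration by at most $d(p-1)$, and induces multiplication by $-(f^*)^{p-1}$ on $\Lambda_\nu$. Hence $N_a\geq\varrho$, where $\varrho$ is the rank of the latter map. It follows that
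\[\Big|\sum_aN_ae_p(a)\Big|=\Big|\sum_a(N_a-\varrho)e_p(a)\Big|\leq p^\nu-p\varrho.\qedhere\]
\end{proof}

Unlike the exponential sum, the quantity $\Delta$ behaves well under degeneration.

\begin{lem}\label{lem:degen}
Let $f$ be a form. If $g$ arises from $f$ by a linear substitution, not necessarily invertible, then $\Delta(f)\leq\Delta(g)$. Moreover
\[\Delta(f(\bs{x})-f(\bs{x}'))\leq\Delta(\bs{y}\cdot\nabla f(\bs{x})).\]
\end{lem}
\begin{proof}
We may suppose that $\mb{L}$ is algebraically closed. The ideal $(x_1^p,\dots,x_\nu^p)$ is invariant under $GL_\nu(\mb{L})$. So $\Delta$ is unchanged by invertible substitutions, and plainly also by scaling the form or adjoining unused variables. By the semicontinuity of rank, $\Delta$ can only increase on passing to a Zariski limit. After adjoining variables, every substitution is a limit of invertible ones, which gives the first assertion. For the second, let $\epsilon\to0$ in $\epsilon^{-1}(f(\bs{x}+\epsilon\bs{y})-f(\bs{x}))$.
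\end{proof}

We are thus led to regard $\Lambda_\nu$ as a module over a polynomial ring whose variables act as the derivatives of $f$. Let $\mc{R}=\mb{L}[u_1,\dots,u_n]$, where $n=2k+1\geq3$. For a bounded complex $\mc{Y}$, write $\mf{h}(\mc{Y})$ for the total dimension of its homology. This is subadditive on short exact sequences of complexes. In particular, tensoring with a complex of free $\mc{R}$-modules of total rank $\varrho$ multiplies $\mf{h}$ by at most $\varrho$. We write $\mc{K}(\ell_1,\dots,\ell_c)$ for a Koszul complex.

The next lemma provides a nearly invertible matrix of linear forms inside a resolution of a small module. Its proof is deferred to the appendix.

\begin{lem}\label{lem:pure}
Let $L\geq1$ be an integer, and let $v\geq3$ and $w\geq1$ be odd integers. Put
\[\varepsilon=(w\sqrt{L})^{-1},\qquad\Gamma=(6v)^{2L}.\]
There is a graded $\mc{R}$-module $W$ of finite length with a free resolution $\mc{P}_n\to\dots\to\mc{P}_0$, denoted by $\mc{P}$, with the following properties.
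\begin{enumerate}
\item[(i)] The modules $\mc{P}_{k+1}$ and $\mc{P}_k$ have the same rank $\beta\geq1$, and the map $\Theta$ between them is a matrix of linear forms.
\item[(ii)] Over the fraction field of $\mc{R}$, we have $\rk\Theta\geq(1-\varepsilon)\beta$.
\item[(iii)] The total rank of $\mc{P}$ is at most $\Gamma\beta$.
\item[(iv)] As $n\to\infty$ with $L,v,w$ fixed, $\dim_{\mb{L}}W\leq\beta\big(\frac{wv}{2(v-1)}+o(1)\big)^n$.
\end{enumerate}
\end{lem}

Let $\mc{C}$ be the two-term complex given by $\Theta$. We show that $\Theta$ remains nearly invertible, in a strong sense, on any module $M$ for which $M\otimes\mc{P}$ is nearly exact.

\begin{lem}\label{lem:powers}
For any finite-dimensional $\mc{R}$-module $M$ and any $j\geq0$, we have
\[\mf{h}(M\otimes\mc{C}^{\otimes j})\leq(2\varepsilon\beta)^j\dim M+2j(2\Gamma\beta)^j\beta^{-1}\mf{h}(M\otimes\mc{P}).\]
\end{lem}
\begin{proof}
We may suppose that $j\geq1$. Let $\mc{P}_{\geq i}$ and $\mc{P}_{<i}$ be the two parts into which $\mc{P}$ is divided at the index $i$. We place the first in homological degrees $\geq0$, with $\mc{P}_i$ in degree $0$, and the second in degrees $\leq0$, with $\mc{P}_{i-1}$ in degree $0$. Then $\mc{C}$ is a subcomplex of $\mc{P}_{\geq k}$, and the quotient is a shift of $\mc{P}_{\geq k+2}$. So it suffices to show that each of the $2^j$ complexes
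\[\mc{Y}=M\otimes\mc{P}_{\geq i_1}\otimes\dots\otimes\mc{P}_{\geq i_j}\qquad(i_1,\dots,i_j\in\{k,k+2\})\]
satisfies
\begin{equation}\label{eq:Y}
\mf{h}(\mc{Y})\leq(\varepsilon\beta)^j\dim M+2j(\Gamma\beta)^{j-1}\mf{h}(M\otimes\mc{P}).\end{equation}

Since $\mc{P}$ is exact over the fraction field, the alternating sum of the ranks in either $\mc{P}_{\geq k}$ or $\mc{P}_{\geq k+2}$ is $\beta-\rk\Theta$. Hence the Euler characteristic of $\mc{Y}$ is at most $(\varepsilon\beta)^j\dim M$. Also $\mf{h}(\mc{Y})$ exceeds this Euler characteristic by at most twice the dimension of the homology of $\mc{Y}$ in positive degrees.

To bound the latter, note that the differential $\mc{P}_i\to\mc{P}_{i-1}$ defines a map of complexes $\mc{P}_{\geq i}\to\mc{P}_{<i}$, whose cone is a shift of $\mc{P}$. Replace the factors $\mc{P}_{\geq i}$ of $\mc{Y}$ by $\mc{P}_{<i}$, one at a time. By the long exact sequence and (iii), each replacement lowers the dimension of the homology in positive degrees by at most $(\Gamma\beta)^{j-1}\mf{h}(M\otimes\mc{P})$. After $j$ steps the complex has no terms of positive degree. This proves \eqref{eq:Y}.
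\end{proof}

We now pass from the matrix $\Theta$ to a generic scalar linear form, by differentiating with respect to its coefficients.

\begin{lem}\label{lem:generic}
Let $V$ be a finite-dimensional $\mc{R}$-module killed by $u_1^p,\dots,u_n^p$. Let $\ell=\lambda_1u_1+\dots+\lambda_nu_n$, where the $\lambda_i$ are algebraically independent over $\mb{L}$. Then the number of short blocks of $\ell$ on $V\otimes\mb{L}(\bs{\lambda})$ is at most
\[2\beta^{-1}\dim\ker(\Theta:V^\beta\to V^\beta).\]
\end{lem}
\begin{proof}
Let $U_a$ be the kernel of $\ell^a$. Suppose that $1\leq a<p$ and $x\in U_a$. On applying $\partial=\partial/\partial\lambda_i$ to $\ell^ax=0$, we get $\ell^{a-1}(au_ix+\ell\,\partial x)=0$. Multiplication by $\ell$ shows that $\partial x\in U_{a+1}$. Since $a\neq0$ in $\mb{L}$, we conclude that
\begin{equation}\label{eq:derivative}
u_iU_a\subseteq\ell U_{a+1}+U_{a-1}.\end{equation}
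Fix a parity, and let $a$ run over the integers of that parity with $1\leq a<p$. With $j(a)=\lfloor(a-1)/2\rfloor$, put
\[Z=\sum_a\ell^{j(a)}U_a,\qquad Z'=\sum_a\big(\ell^{j(a)+1}U_{a+1}+\ell^{j(a)}U_{a-1}\big).\]
Then $Z'\subseteq Z$, and $u_iZ\subseteq Z'$ for all $i$ by \eqref{eq:derivative}. Thus $\Theta$ maps $Z^\beta$ into $(Z')^\beta$, and its kernel has dimension at least $\beta\dim(Z/Z')$.

Both $Z$ and $Z'$ split along any Jordan decomposition. In a block of size $b$, the space $\ell^jU_a$ is the invariant subspace of dimension $\max\{0,\min(a,b)-j\}$. Suppose that $b<p$ has the chosen parity. Taking $a=b$ shows that $Z$ has dimension at least $b-j(b)$ in this block. On the other hand, in each of the cases $a\leq b-2$, $a=b$ and $a\geq b+2$, the two summands of $Z'$ have dimension at most $b-j(b)-1$ there. So $\dim(Z/Z')$ is at least the number of short blocks of the chosen parity. The lemma follows on adding the two parities.
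\end{proof}

The last two lemmata combine as follows.

\begin{lem}\label{lem:koszul}
Let $M$ be a finite-dimensional $\mc{R}$-module killed by $u_1^p,\dots,u_n^p$. Let $\ell_1,\dots,\ell_c$ be linear forms whose $cn$ coefficients are algebraically independent over $\mb{L}$. Then, over the field generated by these coefficients,
\[\mf{h}(M\otimes\mc{K}(\ell_1,\dots,\ell_c))\leq(2/p+4\varepsilon)^c\dim M+2c(2/p+4\Gamma)^c\beta^{-1}\mf{h}(M\otimes\mc{P}).\]
\end{lem}
\begin{proof}
Let $\mc{Y}$ be a tensor product of $M$, some copies of $\mc{C}$, and $\mc{K}(\ell_1),\dots,\mc{K}(\ell_{i-1})$. Let $V$ be its total homology. Then $\mf{h}(\mc{Y}\otimes\mc{K}(\ell_i))$ is twice the number of Jordan blocks of $\ell_i$ on $V$, and $\mf{h}(\mc{Y}\otimes\mc{C})$ is twice the dimension of the kernel of $\Theta$ on $V^\beta$. At most $(\dim V)/p$ blocks have size $p$. Lemma \ref{lem:generic}, applied over the field of definition of $\mc{Y}$, therefore gives
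\[\mf{h}(\mc{Y}\otimes\mc{K}(\ell_i))\leq(2/p)\mf{h}(\mc{Y})+(2/\beta)\mf{h}(\mc{Y}\otimes\mc{C}).\]
Using this for $i=c,c-1,\dots,1$, we obtain
\[\mf{h}(M\otimes\mc{K}(\ell_1,\dots,\ell_c))\leq\sum_{j=0}^c\binom{c}{j}(2/p)^{c-j}(2/\beta)^j\mf{h}(M\otimes\mc{C}^{\otimes j}).\]
It remains to insert Lemma \ref{lem:powers}.
\end{proof}

The following lemma converts a bound for Koszul homology into a bound for short blocks.

\begin{lem}\label{lem:tate}
Let $M$ be a finite-dimensional graded module over $\mb{L}[z_1,\dots,z_c]$. Then the number of short blocks of $y_1z_1+\dots+y_cz_c$ on $M\otimes_{\mb{L}}\mb{L}[\bs{y}]/(y_1^p,\dots,y_c^p)$ is at most
\[(2p^2/9)^c\,\mf{h}(M\otimes\mc{K}(z_1,\dots,z_c)).\]
\end{lem}
\begin{proof}
For a vector space with an operator $D$ satisfying $D^p=0$, let $\tau$ be the number of short blocks. Then
\[2\tau=\dim(\ker D/\operatorname{im}D^{p-1})+\dim(\ker D^{p-1}/\operatorname{im}D).\]
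These are the homology groups of the periodic complex with differentials $D$ and $D^{p-1}$. So in a short exact sequence, the value of $\tau$ on any term is at most the sum of its values on the other two. The minimal free resolution of $M$ has total rank $\mf{h}(M\otimes\mc{K}(\bs{z}))$. It is thus enough to show that $\tau\leq(2p^2/9)^c$ when $M$ is replaced by $\mb{L}[\bs{z}]$.

Write $J_a$ for a block of size $a$, and let $D$ act on tensor products as $D\otimes1+1\otimes D$. The space in question is the $c$-th tensor power of $\mb{L}[z,y]/(y^p)$, with $D=yz$ on each factor. The monomials show that this factor is the sum of $J_1\oplus\dots\oplus J_{p-1}$ and copies of $J_p$. We recall the classical rules that $J_a\otimes J_p$ is a sum of copies of $J_p$, and that $J_2\otimes J_a\cong J_{a-1}\oplus J_{a+1}$ for $1\leq a<p$ (see \cite{hanmonsky}). They show that the additive function $\varphi$ defined by $\varphi(J_a)=\sin(a\pi/p)/\sin(\pi/p)$ is multiplicative on tensor products. Since $\varphi(J_a)\geq1$ for $a<p$ and $\varphi(J_p)=0$, we get
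\[\tau\leq\varphi(J_1\oplus\dots\oplus J_{p-1})^c=\big(2\sin^2(\pi/2p)\big)^{-c}.\]
Finally, $\sin(\pi/2p)\geq3/(2p)$ for $p\geq3$.
\end{proof}

We can now prove the algebraic form of Theorem \ref{thm:sums}.

\begin{lem}\label{lem:key}
There is a number $\gamma=\gamma(p,d)$, with $\gamma^{-1}\ll H(d^2\log2H+\log p)$ for an absolute implicit constant, such that the following holds. Let $n$ be odd, and let $G_1,\dots,G_n\in\mb{L}[x_1,\dots,x_n]$ be forms of degree $d-1$ with no non-trivial common zero over $\overline{\mb{L}}$. Then
\[\Delta(y_1G_1(\bs{x})+\dots+y_nG_n(\bs{x}))\leq2^{-\gamma n+o(n)}\]
as $n\to\infty$, uniformly in the $G_i$.
\end{lem}
\begin{proof}
Let $M=\Lambda_n$, with $u_i$ acting as $G_i$. Both $G_1,\dots,G_n$ and $x_1^p,\dots,x_n^p$ are regular sequences in $\mb{L}[\bs{x}]$. Hence the Koszul homology of the first on $\Lambda_n$ equals the Koszul homology of the second on $\mb{L}[\bs{x}]/(G_1,\dots,G_n)$, a ring of dimension $(d-1)^n$ over $\mb{L}$. This gives $\dim\Tor^{\mc{R}}(M,\mb{L})\leq(2(d-1))^n$. Filtering $W$ by copies of $\mb{L}$ and using Lemma \ref{lem:pure}(iv), we find that
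\begin{equation}\label{eq:theta}
\frac{\mf{h}(M\otimes\mc{P})}{\beta p^n}\leq(\theta+o(1))^n,\qquad\text{where}\quad\theta=\frac{(d-1)wv}{p(v-1)}.\end{equation}

We next choose the parameters. If $p\geq3(d-1)$, take $v=3$, and let $w$ be the largest odd integer not exceeding $p/(3(d-1))$. Then $\theta\leq1/2$. Otherwise take $w=1$, and let $v$ be the odd integer in $[2H,2H+2)$. Then $\theta=(1-1/H)/(1-1/v)$. In either case
\[\log(1/\theta)\geq1/(2H),\qquad3\leq v\leq4H,\qquad p/w\leq9(d-1).\]
Put $L=\lceil(16p/w)^2\rceil$, so that $p\varepsilon\leq1/16$ and $\log\Gamma\ll d^2\log2H$. Finally, let
\[\gamma=(2H\log(2p\Gamma))^{-1},\qquad c=\lfloor\gamma n\rfloor.\]

With $\ell_1,\dots,\ell_c$ as in Lemma \ref{lem:koszul}, the form $\sum_{j\leq c}y_j\ell_j(G_1,\dots,G_n)$ arises from $\sum_iy_iG_i$ by a linear substitution. By Lemmata \ref{lem:degen}, \ref{lem:tate} and \ref{lem:koszul} in turn, together with \eqref{eq:theta}, we have
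\begin{align*}
\Delta\Big(\sum_iy_iG_i\Big)&\leq p\cdot p^{-n-c}(2p^2/9)^c\,\mf{h}(M\otimes\mc{K}(\ell_1,\dots,\ell_c))\\
&\leq p\Big(\frac{4+8p\varepsilon}{9}\Big)^c+2cp\Big(\frac{4+8p\Gamma}{9}\Big)^c(\theta+o(1))^n\\
&\leq p2^{-c}+2cp(p\Gamma)^c(\theta+o(1))^n.
\end{align*}
Since $\theta\leq(2p\Gamma)^{-\gamma}$, both terms are at most $2^{-\gamma n+o(n)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sums}]
Suppose first that $q=p$. Write $S(f)$ for the left side of \eqref{eq:adm}, and let $n$ be the largest odd integer with $n\leq r(f)$. Over $\overline{\mb{F}}_p$ there is a subspace of dimension $n$ on which the derivatives of $f^*$ have no non-trivial common zero. The same then holds for $n$ general linear combinations of them. Thus $\bs{y}\cdot\nabla f^*(\bs{x})$ specialises, by a linear substitution, to a form of the kind treated in Lemma \ref{lem:key}. Applying Lemma \ref{lem:filtration} to $f(\bs{x})-f(\bs{x}')$, and then Lemma \ref{lem:degen}, we obtain
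\[S(f)^2\leq2^{-\gamma r(f)+o(r(f))}.\]
Now replace $f$ by a sum of $j$ copies of $f$ in disjoint sets of variables. This raises $S(f)$ to the $j$-th power and multiplies $r(f)$ by $j$. Letting $j\to\infty$ gives $S(f)\leq2^{-\gamma r(f)/2}$.

If $q=p^a$, a choice of basis turns $\tr f$ into a polynomial over $\mb{F}_p$, of degree at most $d$, in $a\nu$ variables. Over $\overline{\mb{F}}_p$ its part of degree $d$ is equivalent to the sum of the $a$ Frobenius conjugates of $f^*$, in disjoint sets of variables. So $r(\tr f)=ar(f)$, and $S(f)\leq2^{-\gamma ar(f)/2}=q^{-\sigma'r(f)}$ with $\sigma'=\gamma\log2/(2\log p)$. The theorem follows from the lower bound for $\gamma$.
\end{proof}

For large fields we use instead a consequence of the work of Deligne, Katz \cite{katz} and Wan and Zhang \cite{wanzhang}.

\begin{lem}\label{lem:large}
If $p\nmid d$ and $q>(d-1)^2$, then $\sigma=\frac12-\log_q(d-1)$ is admissible.
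\end{lem}
\begin{proof}
Under these hypotheses, the estimate recorded at the end of \S2 of \cite{haseliu} states that, for $f$ of degree $d$, the left side of \eqref{eq:adm} is at most
\[\big(1-(d-1)q^{-1/2}\big)^{-1}\big((d-1)q^{-1/2}\big)^{r(f)}.\]
The first factor is removed by taking many copies of $f$, as above.
\end{proof}

\section{Dissection into major and minor arcs}
We return to the notation of \S2. For $0\leq\kappa\leq P/(d+2)$, let $\mf{M}(\kappa)$ be the set of points $\bs{a}/g+\bs{\beta}\in\mb{T}^R$ in which $g$ is monic, $(a_1,\dots,a_R,g)=1$, and
\[\size{\bs{a}}<\size{g}\leq\wh{\kappa},\qquad\size{\bs{\beta}}\leq\wh{\kappa}\wh{P}^{-d}.\]
Put $\mf{m}(\kappa)=\mb{T}^R\setminus\mf{M}(\kappa)$. Our goal in this section is to show that $r_Q$ is large on $\mf{m}(\kappa)$.

Differentiation shows that $\bs{y}\in\mc{V}_Q^s\otimes\overline{\mb{F}}_q$ satisfies $\nabla f_{\bs{\alpha}}(\bs{y})=\bs{0}$ precisely when
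\begin{equation}\label{eq:singular}
\size{\{\bs{\alpha}\nabla\bs{G}(\bs{y})\}}<\wh{Q}^{-1}.\end{equation}
We call such $\bs{y}$ \emph{singular} for $\bs{\alpha}$. Codimension is subadditive for intersections of cones. Hence every subspace of dimension greater than $r_Q(\bs{\alpha})$ contains a non-zero singular point, the quantity $r(f)$ does not increase when $f$ is restricted to a subspace, and
\begin{equation}\label{eq:subadd}
r_Q(\bs{\alpha}-\bs{\alpha}')\leq r_Q(\bs{\alpha})+r_Q(\bs{\alpha}').\end{equation}

\begin{lem}\label{lem:subspace}
There are linearly independent $\bs{v}_1,\dots,\bs{v}_B\in\mb{A}^s$ such that the tuple $\bs{y}(\bs{z})=z_1\bs{v}_1+\dots+z_B\bs{v}_B$ satisfies
\[\size{\bs{\lambda}\nabla\bs{G}(\bs{y}(\bs{z}))}\asymp\size{\bs{\lambda}}\size{\bs{z}}^{d-1}\]
for all tuples $\bs{\lambda}$ and $\bs{z}$ over $\overline{\mb{F}}_q((1/t))$.
\end{lem}
\begin{proof}
As $\mb{K}$ is infinite, we can choose the $\bs{v}_i$ to span a space meeting $V^*$ only at the origin. The coordinates of $\bs{\lambda}\nabla\bs{G}(\bs{y}(\bs{z}))$ have bidegree $(1,d-1)$, and vanish simultaneously over $\overline{\mb{K}}$ only if $\bs{\lambda}=\bs{0}$ or $\bs{z}=\bs{0}$. By the Nullstellensatz, a power of each $\lambda_iz_l$ is a combination of them, with bihomogeneous coefficients defined over $\mb{K}$. Taking $\size{\lambda_i}$ and $\size{z_l}$ maximal gives the lower bound. The upper bound is trivial.
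\end{proof}

We first bound $r_Q(\bs{\beta})$ in terms of the size of $\bs{\beta}$ alone.

\begin{lem}\label{lem:small}
If $\bs{\beta}\in\mb{K}_\infty^R$ and $\size{\bs{\beta}}=q^{-j}$, then for every $Q\geq1$ we have
\[r_Q(\bs{\beta})\geq\frac{B}{d-1}\min\{j,\,dQ-j,\,Q\}-O(1).\]
\end{lem}
\begin{proof}
Let $c$ be a large constant. Consider the tuples $\bs{z}$ over $\overline{\mb{F}}_q[t]$ that involve only those powers $t^l$ with
\[\max\Big\{0,\frac{j-Q}{d-1}\Big\}+c\leq l\leq\min\Big\{Q,\frac{j}{d-1}\Big\}-c.\]
If $\bs{z}\neq\bs{0}$, then $\bs{y}(\bs{z})$ has degree less than $Q$, and Lemma \ref{lem:subspace} gives
\[\wh{Q}^{-1}\leq\size{\bs{\beta}\nabla\bs{G}(\bs{y}(\bs{z}))}<1.\]
So $\bs{y}(\bs{z})$ is not singular for $\bs{\beta}$. Hence $r_Q(\bs{\beta})$ is at least $B$ times the number of permitted $l$. This number is at least $\min\{j,dQ-j,Q\}/(d-1)-O(1)$.
\end{proof}

\begin{lem}\label{lem:minor}
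If $\bs{\alpha}\in\mf{m}(\kappa)$, then $r_Q(\bs{\alpha})\geq B\kappa/(R(d-1))-O(1)$.
\end{lem}
\begin{proof}
Let $c$ be a large constant, put $\mu=(\kappa-c)/(R(d-1))$, and suppose that $r_Q(\bs{\alpha})\leq B\mu$. Then there is a non-zero $\bs{z}$ of degree at most $\mu$ for which $\bs{y}(\bs{z})$ is singular. By Lemma \ref{lem:subspace}, the matrix $\nabla\bs{G}(\bs{y}(\bs{z}))$ has a non-singular $R\times R$ submatrix. Its determinant $g_0$, and the entries of its adjugate, have degree at most $R(d-1)\mu+O(1)\leq\kappa$. Multiplying \eqref{eq:singular} by the adjugate, we obtain
\[\ord g_0\leq\kappa,\qquad\size{\{g_0\bs{\alpha}\}}<\wh{\kappa}\wh{Q}^{-1}.\]
These are linear conditions, defined over $\mb{F}_q$, on the coefficients of $g_0$. They therefore have a non-zero solution in $\mb{A}$. So we may write $\bs{\alpha}=\bs{a}/g+\bs{\beta}$, with $\bs{a}/g$ in lowest terms, $\size{\bs{a}}<\size{g}\leq\wh{\kappa}$ and $\size{\bs{\beta}}<\wh{\kappa}\wh{Q}^{-1}$. Since $\bs{\alpha}\notin\mf{M}(\kappa)$, we have $\size{\bs{\beta}}=q^{-j}$ with $Q-\kappa<j<dP-\kappa$.

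Put $l=\ord g$. For $\bs{y}\in\mc{V}_{Q-l}^s$ we have $f_{\bs{\alpha}}(g\bs{y})=f_{g^d\bs{\beta}}(\bs{y})$. Lemma \ref{lem:small} now yields
\[r_Q(\bs{\alpha})\geq r_{Q-l}(g^d\bs{\beta})\geq\frac{B}{d-1}\min\{j-dl,\,dQ-j,\,Q-l\}-O(1).\]
As $Q=P-O(1)$ and $P\geq(d+2)\kappa$, each entry of the minimum is at least $\kappa-O(1)$, with constants independent of $c$. This contradicts our supposition when $c$ is large.
\end{proof}

\section{Minor arc estimate}
Lemma \ref{lem:small} shows that the points at which $r_Q$ is small repel one another. This limits their measure.

\begin{lem}\label{lem:measure}
For every $\lambda\geq0$, we have
\[\Vol\{\bs{\alpha}\in\mb{T}^R:r_Q(\bs{\alpha})\leq\lambda\}\ll\wh{P}^{-Rd}q^{2Rd(d-1)\lambda/B}.\]
\end{lem}
\begin{proof}
Put $Y=2(d-1)\lambda/B+c$, with $c$ a large constant. If $Y>Q$, the right side is $\gg1$ and there is nothing to prove. Suppose that $Y\leq Q$. By \eqref{eq:subadd} and Lemma \ref{lem:small}, any two points $\bs{\alpha},\bs{\alpha}'$ of the set satisfy
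\[\size{\bs{\alpha}-\bs{\alpha}'}>\wh{Y}^{-1}\qquad\text{or}\qquad\size{\bs{\alpha}-\bs{\alpha}'}<\wh{Y}\wh{Q}^{-d}.\]
Divide $\mb{T}^R$ into $O(\wh{Y}^R)$ balls of radius $\wh{Y}^{-1}$. The part of our set in each lies in one ball of radius $\wh{Y}\wh{Q}^{-d}$. So its measure is $O(\wh{Y}^{2R}\wh{P}^{-Rd})$, which suffices because $d\geq2$.
\end{proof}

From now on we assume that $\sigma$ is admissible and that
\begin{equation}\label{eq:delta}
\delta=\frac{\sigma B-2Rd(d-1)}{R(d-1)}>0.\end{equation}

\begin{lem}\label{lem:minorarcs}
Uniformly for $0\leq\kappa\leq P/(d+2)$, we have
\[\int_{\mf{m}(\kappa)}|T(\bs{\alpha})|\dd\bs{\alpha}\ll\wh{P}^{-Rd}\wh{\kappa}^{-\delta}.\]
\end{lem}
\begin{proof}
By \eqref{eq:Tbound} and Lemma \ref{lem:measure}, the points with $r_Q(\bs{\alpha})=\lambda$ contribute
\[\ll\wh{P}^{-Rd}q^{-(\sigma-2Rd(d-1)/B)\lambda}.\]
We sum this geometric series over the integers $\lambda$ allowed by Lemma \ref{lem:minor}.
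\end{proof}

\section{Major arc analysis}
Define the averages
\[S(g,\bs{a})=\size{g}^{-s}\sum_{\size{\bs{y}}<\size{g}}E(\bs{a}\cdot\bs{F}(h\bs{y}+\bs{b})/g),\qquad I(\bs{\gamma})=\wh{N}^s\int_{\mc{B}}E(\bs{\gamma}\cdot\bs{F}(\bs{z}))\dd\bs{z}.\]
On the major arcs, $T(\bs{\alpha})$ factorises without any error.

\begin{lem}\label{lem:major}
If $P$ is large and $\bs{a}/g+\bs{\beta}$ is as in the definition of $\mf{M}(\kappa)$, then
\[T(\bs{a}/g+\bs{\beta})=S(g,\bs{a})I(m^d\bs{\beta}).\]
\end{lem}
\begin{proof}
Divide $m\mc{B}$ into cosets of $gh\mb{T}^s$. If $\bs{x}$ and $\bs{x}'$ lie in the same coset, then
\[\size{\bs{\beta}\cdot(\bs{F}(\bs{x})-\bs{F}(\bs{x}'))}\ll\wh{\kappa}^2\wh{P}^{-1}\leq\wh{P}^{-1/2}.\]
So $E(\bs{\beta}\cdot\bs{F}(\bs{x}))$ is constant on each coset. The points of $\mc{X}$ in a coset are of the form $h\bs{y}+\bs{b}$, with $\bs{y}$ running over a complete set of residues modulo $g$. Hence $T(\bs{a}/g+\bs{\beta})$ is $S(g,\bs{a})$ times the mean of $E(\bs{\beta}\cdot\bs{F}(\bs{x}))$ over $m\mc{B}$. That mean is $I(m^d\bs{\beta})$, by homogeneity.
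\end{proof}

With $g$ monic and $(a_1,\dots,a_R,g)=1$, put
\[\mf{S}(\kappa)=\sum_{\size{\bs{a}}<\size{g}\leq\wh{\kappa}}S(g,\bs{a}),\qquad\mc{J}(\kappa)=\int_{\size{\bs{\gamma}}\leq\wh{\kappa}}I(\bs{\gamma})\dd\bs{\gamma}.\]
Define $\mf{S}^*(\kappa)$ and $\mc{J}^*(\kappa)$ in the same way, using $|S(g,\bs{a})|$ and $|I(\bs{\gamma})|$. The arcs about distinct fractions are disjoint, since $3\kappa<dP$. Lemma \ref{lem:major} therefore gives
\begin{equation}\label{eq:major}
\begin{aligned}
\int_{\mf{M}(\kappa)}T(\bs{\alpha})\dd\bs{\alpha}&=\wh{P}^{-Rd}\mf{S}(\kappa)\mc{J}(\kappa),\\
\int_{\mf{M}(\kappa)}|T(\bs{\alpha})|\dd\bs{\alpha}&=\wh{P}^{-Rd}\mf{S}^*(\kappa)\mc{J}^*(\kappa).
\end{aligned}\end{equation}

\section{Singular series and singular integral}
Let $\mf{S}$ and $\mc{J}$ be the limits of $\mf{S}(\kappa)$ and $\mc{J}(\kappa)$ as $\kappa\to\infty$. Their convergence can be read off from the minor arc estimate.

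\begin{lem}\label{lem:converge}
Both $\mf{S}$ and $\mc{J}$ converge absolutely, and $\mf{S}\mc{J}-\mf{S}(\kappa)\mc{J}(\kappa)\ll\wh{\kappa}^{-\delta}$.
\end{lem}
\begin{proof}
Given $\kappa'>\kappa$, choose a large $P\geq(d+2)\kappa'$. As $\mf{M}(\kappa')\setminus\mf{M}(\kappa)\subseteq\mf{m}(\kappa)$, it follows from \eqref{eq:major} and Lemma \ref{lem:minorarcs} that
\[\mf{S}^*(\kappa')\mc{J}^*(\kappa')-\mf{S}^*(\kappa)\mc{J}^*(\kappa)\ll\wh{\kappa}^{-\delta},\]
uniformly in $\kappa'$. The functions $\mf{S}^*$ and $\mc{J}^*$ are non-decreasing. They are positive, because $S(1,\bs{0})=1$ and $I(\bs{\gamma})=1$ near the origin. So both are bounded. The left side of the last display also majorises $|\mf{S}(\kappa')\mc{J}(\kappa')-\mf{S}(\kappa)\mc{J}(\kappa)|$, and we may let $\kappa'\to\infty$.
\end{proof}

Positivity is established in the usual way (compare \S\S7--8 of \cite{lee}).

\begin{lem}\label{lem:positive}
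If $\mc{B}$ contains a non-singular real point of $X$, then $\mc{J}>0$. If for every $\varpi$ there is a non-singular point of $X$ of the form $h\bs{y}+\bs{b}$, with $\bs{y}$ a tuple of $\varpi$-adic integers, then $\mf{S}>0$.
\end{lem}
\begin{proof}
For a positive integer $l$, orthogonality gives
\[\mc{J}(l-1)=\wh{N}^sq^{Rl}\Vol\{\bs{z}\in\mc{B}:\size{\bs{F}(\bs{z})}<q^{-l}\}.\]
Near a non-singular zero the $F_i$ form part of a system of analytic coordinates, so the volume is $\gg q^{-Rl}$. Thus $\mc{J}>0$.

By the Chinese remainder theorem, orthogonality and Lemma \ref{lem:converge}, the series $\mf{S}$ is the absolutely convergent product over $\varpi$ of the densities
\[\lim_{l\to\infty}\size{\varpi}^{l(R-s)}\#\{\bs{y}\bmod\varpi^l:\bs{F}(h\bs{y}+\bs{b})\equiv\bs{0}\bmod\varpi^l\}.\]
Each of these is positive by Hensel's lemma, and hence so is the product.
\end{proof}

\section{Conclusion}
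Take $\kappa=P/(d+2)$, and combine \eqref{eq:count} and \eqref{eq:major} with Lemmata \ref{lem:minorarcs} and \ref{lem:converge}. We find that, whenever $\sigma$ is admissible and $\sigma B>2Rd(d-1)$,
\begin{equation}\label{eq:generic}
\rho_{h,\bs{b}}(m)=\wh{Q}^s\wh{P}^{-Rd}\big(\mf{S}\mc{J}+O(\wh{P}^{-\delta/(d+2)})\big),\end{equation}
with $\delta$ given by \eqref{eq:delta}. If moreover
\begin{equation}\label{eq:final}
\sigma B\geq4Rd(d-1),\end{equation}
then $\delta\geq2d\geq d+2$, and the error term is $O(\wh{P}^{-1})$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We check \eqref{eq:final}, using \eqref{eq:B}. If $q\geq d^3$ and $p\nmid d$, then $\sigma=1/6$ is admissible by Lemma \ref{lem:large}, and $s-\dim\Sing X\geq24Rd^2$ suffices. If $q<d^3$ and $p>d$, then $\log p\leq3\log d$. Theorem \ref{thm:sums} supplies an admissible $\sigma$ with
\[\sigma^{-1}\ll d^2H(\log2H)\log d,\]
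the implicit constant being absolute. We always have $H\leq(d+1)/2$, and $H<2$ when $p\geq2d$. So \eqref{eq:final} holds in each of the stated cases, if $C$ is large enough.

Now apply \eqref{eq:generic} with $h=1$, $\bs{b}=\bs{\xi}=\bs{0}$, $N=0$ and $m=t^P$. Then $Q=P$ and $\rho_{h,\bs{b}}(m)=\rho(P)$. By homogeneity, a non-singular real point can be scaled into $\mb{T}^s$, and a non-singular $\varpi$-adic point can be made integral. Lemma \ref{lem:positive} thus completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wa}]
We argue as in \cite{skinner} and \cite{lee}. Suppose that we wish to approximate a non-singular real point $\bs{\zeta}_\infty$ and non-singular $\varpi_i$-adic points $\bs{\zeta}_i$, for finitely many distinct $\varpi_i$. After multiplying all of them by a non-zero element of $\mb{A}$, we may assume that the $\bs{\zeta}_i$ are integral. Let $N$ be large. Take $h=\prod_i\varpi_i^N$ and $\bs{\xi}=\bs{\zeta}_\infty$, and choose $\bs{b}$ with $\bs{b}\equiv\bs{\zeta}_i\pmod{\varpi_i^N}$ for all $i$. The hypotheses of Lemma \ref{lem:positive} hold, since $h$ is a unit at every other $\varpi$. By \eqref{eq:generic}, if $m\equiv1\pmod h$ is monic of large degree, then $\mc{X}$ contains a zero $\bs{x}$ of $\bs{F}$. The rational point $\bs{x}/m$ lies in $\mc{B}$, and is congruent to $\bs{\zeta}_i$ modulo $\varpi_i^N$ for each $i$. It is non-singular when $N$ is large, being close to $\bs{\zeta}_\infty$.
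\end{proof}

\appendix
\section{A family of pure resolutions}
Here we prove Lemma \ref{lem:pure}. We use Theorem 0.1 of Eisenbud and Schreyer \cite{es}. This states that, over any field and for any integers $d_0<\dots<d_n$, there is a non-zero graded $\mc{R}$-module $W$ of finite length whose minimal free resolution has terms $\mc{P}_i=\mc{R}(-d_i)^{\beta_i}$ for $0\leq i\leq n$. Put $g(z)=\prod_i(z-d_i)$. Since $\sum_i(-1)^i\beta_iz^{d_i}$ is $(1-z)^n$ times the Hilbert series of $W$, we have the equations of Herzog and K\"uhl \cite{hk}, in the form
\begin{equation}\label{eq:hk}
\beta_i=n!\,(\dim W)/|g'(d_i)|.\end{equation}
Only the differences of the $d_i$ matter here, so we are free to take the $d_i$ in $\mb{Z}+\frac12$.

Let $x_1<x_2<\cdots$ be the elements of the set
\[\{j+\tfrac12:j\geq L\}\setminus\{v(j+\tfrac12):j\geq L\},\]
where $j$ runs over integers. Then $\sum_jx_j^{-2}\leq1/L$, and $x_j\sim jv/(v-1)$ as $j\to\infty$. We take the $d_i$ to be the $n+1$ numbers $\pm\frac12,\pm wx_1,\dots,\pm wx_k$. Thus
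\[g(z)=(z^2-\tfrac14)\prod_{j=1}^k(z^2-w^2x_j^2).\]

\begin{proof}[Proof of (i) and (iv)]
We have $d_k=-\frac12$ and $d_{k+1}=\frac12$, so $\Theta$ is linear. As $g$ is even, \eqref{eq:hk} gives $\beta_k=\beta_{k+1}=\beta$, say. Moreover
\[\frac{\dim W}{\beta}=\frac{|g'(\frac12)|}{n!}\leq\frac{w^{2k}(x_1\cdots x_k)^2}{(2k+1)!}.\]
Now $x_1\cdots x_k=k!\,(v/(v-1)+o(1))^k$ and $k!^2/(2k+1)!\leq4^{-k}$, which gives (iv).
\end{proof}

\begin{proof}[Proof of (ii)]
By exactness, $\rk\Theta=\beta_{k+1}-\beta_{k+2}+\cdots$. In view of \eqref{eq:hk}, this is $n!\dim W$ times the absolute value of the sum of the residues of $1/g$ in the right half-plane. Integrating along the imaginary axis, we get
\[\frac{\rk\Theta}{\beta}=\frac1{2\pi}\int_{-\infty}^\infty\prod_{j=1}^k\frac{w^2x_j^2-\frac14}{w^2x_j^2+y^2}\cdot\frac{\dd y}{y^2+\frac14}.\]
The product lies in $[0,1]$, and is at least $1-(y^2+\frac14)/(w^2L)$. If it is replaced by $1$, the right side becomes $1$. Hence
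\[1-\frac{\rk\Theta}{\beta}\leq\frac1{2\pi}\int_{-\infty}^\infty\min\Big\{\frac1{y^2},\frac1{w^2L}\Big\}\dd y=\frac{2}{\pi w\sqrt{L}}\leq\varepsilon.\qedhere\]
\end{proof}

\begin{proof}[Proof of (iii)]
Fix $i\leq k$ and write $x=x_i$. The Betti number $\beta'$ attached to either of $\pm wx$ satisfies
\[\frac{\beta'}{\beta}=\frac1{2wx}\prod_{\substack{j\leq k\\j\neq i}}\frac{w^2x_j^2-\frac14}{w^2|x_j^2-x^2|}\leq\frac1{2x}\prod_{j\neq i}\Big|1-\frac{x^2}{x_j^2}\Big|^{-1}.\]
The last product is over all $j\neq i$, which is permissible because its factors with $j>k$ exceed $1$. Put
\[A_0(z)=\prod_{0\leq j<L}\Big(1-\frac{z^2}{(j+\frac12)^2}\Big),\qquad A(z)=\prod_{j\geq L}\Big(1-\frac{z^2}{(j+\frac12)^2}\Big),\]
so that $A_0(z)A(z)=\cos\pi z$. Then
\[\prod_j\Big(1-\frac{z^2}{x_j^2}\Big)=\frac{A(z)}{A(z/v)}=\frac{\cos\pi z}{A_0(z)A(z/v)}.\]
Differentiating this at $z=x$, we deduce that
\begin{equation}\label{eq:ratio}
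\beta'/\beta\leq|A_0(x)A(x/v)|/(\pi x^2).\end{equation}

By the concavity of the logarithm, $\prod_{0\leq j<L}(j+\frac12)\geq(L/e)^L$. As $x>L$, it follows that $|A_0(x)|\leq(ex/L)^{2L}$. Next let $z_0=\sqrt2(L+\frac12)$. If $0<z\leq z_0$, every factor of $A(z)$ has absolute value at most $1$. If $z>z_0$, every factor of $A_0(z)$ has absolute value at least $(z/z_0)^2$. In both cases $|A(z)|\leq(z_0/z)^{2L}$. Therefore
\[|A_0(x)A(x/v)|\leq(evz_0/L)^{2L}\leq(6v)^{2L}=\Gamma.\]
On summing \eqref{eq:ratio}, we see that the total rank of $\mc{P}$ is at most
\[\beta\big(2+2\Gamma/(\pi L)\big)\leq\Gamma\beta.\qedhere\]
\end{proof}

\end{document}
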